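\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\BB}{\mathbb B}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title[Fatou--Bieberbach domains with real analytic boundary]{Fatou--Bieberbach domains with real analytic boundary in Stein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sublevel sets of the Green function of a generalized H\'enon mapping have real analytic boundary, but they are not biholomorphic to $\CC^2$. We prove that $\CC^n$ itself occurs as a domain with real analytic boundary in a Stein manifold. For $n\geq 10$, we construct a pseudoconvex Runge domain $X\subset\CC^n$ and a closed real analytic Levi-flat hypersurface $M\subset X$ with dense leaves such that $X\setminus M$ is the disjoint union of two Fatou--Bieberbach domains. The domain $X$ can contain any given ball, but it is not all of $\CC^n$.
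\end{abstract}
\maketitle

\section{Introduction}

Let $f(z,w)=(p(z)-aw,z)$ be a generalized H\'enon mapping and $g^+$ its Green function. Two kinds of domains are attached to $f$. For $c>0$, the set $\{g^+<c\}$ is a short $\CC^2$ (\cite{Fornaess}). Its boundary is real analytic and is foliated by dense copies of $\CC$ (\cite{HO}), which are injective Brody curves (\cite{Ahn}). It is not biholomorphic to $\CC^2$, because $g^+$ is bounded on it. An attracting basin of $f$ is biholomorphic to $\CC^2$, but its boundary is irregular; see Cantat and Dujardin (\cite{CD}).

A proper subdomain of an $n$-dimensional complex manifold which is biholomorphic to $\CC^n$ is called a \emph{Fatou--Bieberbach domain}. For such domains in $\CC^n$ and in other Stein manifolds, see \cite{RR}, \cite{Wold}, \cite{Varolin} and \cite{HKR}. The best known result on the regularity of their boundaries is the following.

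\begin{theorem}[Stens{\o}nes \cite{Stensones}]\label{thm:St}
There is a Fatou--Bieberbach domain in $\CC^2$ with $C^\infty$ boundary.
\end{theorem}

Globevnik (\cite{Globevnik}) constructed examples whose boundary is $C^1$-close to a cylinder in a large bidisc. Whether the boundary can be real analytic is a well-known question. Outside the Stein category, real analytic Levi-flat boundaries arise from Halphen's equations; see Guillot (\cite{Guillot}). To our knowledge, no Fatou--Bieberbach domain with real analytic boundary was known in any Stein manifold. We prove that such domains exist.

\begin{theorem}\label{thm:main}
Let $n\geq 10$. There are a pseudoconvex Runge domain $X\subset\CC^n$ and a connected real analytic Levi-flat hypersurface $M$, closed in $X$, with the following properties.
\begin{enumerate}
\item $X\setminus M$ has two components $\Omega^-$ and $\Omega^+$, and both are biholomorphic to $\CC^n$.
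\item Every leaf of the Levi foliation is dense in $M$.
\item In $\CC^n$ we have $\partial\Omega^-=\partial\Omega^+=\overline M=\CC^n\setminus(\Omega^-\cup\Omega^+)$.
\end{enumerate}
Given $R,\epsilon>0$, we can also arrange that $X$ contains the ball $\BB_R$ and that
$$
\Omega^-\cap\BB_R=\{|\varphi|<1\},\qquad \Omega^+\cap\BB_R=\{|\varphi|>1\},
$$
where $\varphi$ is holomorphic on $\BB_R$ and $|\varphi-z_1|<\epsilon$.
\end{theorem}

The main work is in the following abstract version, which we prove first. The last section embeds its manifold in $\CC^{10}$.

\begin{theorem}\label{thm:abstract}
There are a Stein manifold $X$ of dimension $10$ and a closed connected real analytic Levi-flat hypersurface $M\subset X$ with dense leaves such that $X\setminus M$ is the disjoint union of two copies of $\CC^{10}$.
\end{theorem}

\begin{remark}
Theorem \ref{thm:main} does not settle the question for the ambient space $\CC^n$ itself. The boundary of $\Omega^\pm$ in $\CC^n$ is real analytic on its dense open subset $M$, but our $X$ is never equal to $\CC^n$ (Remark \ref{rem:homology}). We also make no claim for $n\leq 9$. The same limitation applies to the question of Forstneri\v c and Wold (\cite{FW}) whether a smooth hypersurface can divide $\CC^n$ into Oka domains: we obtain such a division of $X$ only.
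\end{remark}

The model for the construction is a Blaschke product $H$ with an attracting fixed point at $0$. It has two basins separated by a circle. The usual way to make $H$ injective is to pass to $(H(z)+\epsilon w,z)$. This folds the vertical foliation near the critical points of $H$, and the folds of the iterates accumulate on the boundary. We avoid the folds by lifting $H$ to surfaces of the form $ab^2=q(t)$. Their double fibers absorb the critical points, so the lift is a local biholomorphism. It can be thickened to an embedding which preserves the fibration exactly, and the boundary is then real analytic by construction. The double fibers create $2$-spheres on each side of the boundary. We kill these spheres with a Blaschke product which sends all the special values in the disc to one point.

Multiple fibers were used to produce \'etale endomorphisms of affine surfaces by Dubouloz and Palka (\cite{DP}). We also use the cylinder isomorphism of Danielewski (\cite{Danielewski}), Jouanolou's affine bundle over $\PP^1$, and Anders\'en--Lempert theory.

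Section \ref{sec:Runge} collects facts on Runge embeddings. Section \ref{sec:surfaces} introduces the surfaces, and Section \ref{sec:Blaschke} the Blaschke products. In Section \ref{sec:models}, we thicken the surfaces to Stein manifolds. In Section \ref{sec:balls}, we construct large balls on both sides of the hypersurface. Theorem \ref{thm:abstract} is proved in Section \ref{sec:proof} and Theorem \ref{thm:main} in Section \ref{sec:embedding}.

\subsection*{Notation}
We write $\Delta_T=\{t\in\CC:|t|<T\}$ and $\Delta=\Delta_1$. The ball of radius $R$ about $0$ in a Euclidean space is $\BB_R$. A compact subset of a Stein manifold $V$ is \emph{$V$-convex} if it is convex with respect to the holomorphic functions on $V$. For a vector bundle, $m_\epsilon$ denotes multiplication by $\epsilon$ in the fibers, and the base is identified with the zero section. Our reference for Stein manifolds and for the Oka principle is \cite{Forstneric}.

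\section{Runge embeddings}\label{sec:Runge}

Let $V$ be a Stein manifold. Every $V$-convex set has a basis of Stein Runge neighborhoods. If $U\subset V$ is Stein and Runge, a compact subset of $U$ is $U$-convex if and only if it is $V$-convex. This gives the following observation.

\begin{lemma}\label{lem:convex}
Let $U\subset V$ be Stein and Runge, and let $G$ be a biholomorphism of $U$ onto an open subset of a Stein manifold $E$. If $L\subset G(U)$ is $E$-convex, then $G^{-1}(L)$ is $V$-convex.
\end{lemma}

Let $E$ and $V$ be Stein manifolds of the same dimension and $L\subset E$ a compact set. A \emph{Runge embedding of $L$} is an injective holomorphic map from a neighborhood of $L$ to $V$ which sends $E$-convex subsets of $L$ to $V$-convex sets.

Suppose that $E$ is a vector bundle over $Z$. A \emph{tube} is a holomorphic map from a neighborhood of $Z$ in $E$ to $V$ which embeds $Z$ as a closed submanifold and is locally biholomorphic along $Z$.

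\begin{lemma}\label{lem:tube}
If $g$ is a tube and $L\subset E$ is compact, then $g\circ m_\epsilon$ is a Runge embedding of $L$ for all small $\epsilon>0$. The bound on $\epsilon$ is uniform for a compact continuous family of tubes which agree on $Z$.
\end{lemma}

\begin{proof}
Let $L_0$ be a $Z$-convex set containing the projection of $L$. Then $g$ is injective on a neighborhood $O$ of $L_0$ in $E$. The set $g(L_0)$ is $V$-convex, so it has a Stein Runge neighborhood $U\subset g(O)$. For small $\epsilon$, we have $m_\epsilon(L)\subset O$ and $g(m_\epsilon(L))\subset U$. Apply Lemma \ref{lem:convex} to $G=(g|_O)^{-1}$. For a compact family, $O$ and $U$ can be chosen uniformly.
\end{proof}

We use the Anders\'en--Lempert theorem in the following form.

\begin{theorem}[See \cite{AL}, \cite{FR} and, for $k>0$, \cite{Kutzschebauch}]\label{thm:AL}
Let $k\geq0$, $m\geq2$, and let $L\subset\CC^k\times\CC^m$ be polynomially convex. Let $\Phi_s$, $0\leq s\leq1$, be a smooth family of injective holomorphic maps from a neighborhood of $L$ to $\CC^k\times\CC^m$ which preserve the first $k$ coordinates. Assume that $\Phi_0=\id$ and that every $\Phi_s(L)$ is polynomially convex. Then $\Phi_1$ is a uniform limit on $L$ of automorphisms which preserve the first $k$ coordinates.
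\end{theorem}

\begin{lemma}\label{lem:fibered}
Let $Y\subset\CC^k$ be a closed submanifold, possibly a point, let $L$ be $Y$-convex, and let $B\subset\CC^m$, $m\geq 2$, be a closed ball about $0$. Let $\theta(y,u)=(y,\theta_y(u))$ be a Runge embedding of $L\times B$ in $Y\times\CC^m$. Assume that $y\mapsto D\theta_y(0)\in GL_m(\CC)$ is null-homotopic near $L$. Then there are automorphisms $\Psi$ of $Y\times\CC^m$, preserving $y$, such that $\Psi\circ\theta$ is arbitrarily close to $\id$ on $L\times B$.
\end{lemma}

\begin{proof}
Put $\alpha(y,u)=(y,\theta_y(0)+D\theta_y(0)u)$. This is an automorphism of $U\times\CC^m$ for a Stein Runge neighborhood $U$ of $L$. Hence $\vartheta=\alpha^{-1}\circ\theta$ is a Runge embedding of $L\times B$. The maps $(y,\vartheta_y(su)/s)$, $0\leq s\leq 1$, join $\id$ to $\vartheta$, and they send $L\times B$ to polynomially convex sets. Extend them to a neighborhood in $\CC^k\times\CC^m$ by a local holomorphic retraction onto $Y$. Theorem \ref{thm:AL}, applied to the reversed isotopy, approximates $\vartheta^{-1}$ on $\vartheta(L\times B)$ by automorphisms preserving $y$. Finally, the coefficients of $\alpha^{-1}$ are uniform limits on $L$ of holomorphic maps from $Y$ to $\CC^m$ and to $GL_m(\CC)$, by the theorems of Oka--Weil and Grauert.
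\end{proof}

The next criterion is standard; compare \cite{Wold}.

\begin{lemma}\label{lem:criterion}
Let $\Omega$ be an $n$-dimensional complex manifold, and let $\lambda_\nu$ be injective holomorphic maps from neighborhoods of $\overline{\BB}_{R_\nu}\subset\CC^n$ to $\Omega$, with $R_\nu\to\infty$. Assume that their images of these balls cover $\Omega$, that $\lambda_\nu(\overline\BB_{R_\nu})\subset\lambda_{\nu+1}(\BB_{R_{\nu+1}})$, and that
$$
|\lambda_{\nu+1}^{-1}\circ\lambda_\nu-\id|<2^{-\nu}\quad\textrm{on }\overline\BB_{R_\nu}.
$$
Then $\Omega$ is biholomorphic to $\CC^n$.
\end{lemma}

\begin{proof}
The limit $\Phi=\lim\lambda_\nu^{-1}$ exists locally uniformly, and $|\Phi\circ\lambda_\nu-\id|\leq2^{1-\nu}$ on $\overline\BB_{R_\nu}$. So $\Phi$ is onto by Rouch\'e's theorem. The $\lambda_\nu$-preimages of two given points stay in a fixed ball. By the Cauchy estimates, $\Phi\circ\lambda_\nu$ is injective on that ball for large $\nu$. So $\Phi$ is injective.
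\end{proof}

\section{Surfaces with double fibers}\label{sec:surfaces}

Let $C$ be a Riemann surface and $S\subset C$ a closed discrete set. Let $q$ be the canonical section of the line bundle $\mathcal O(S)$. We define
$$
Y(C,S):=\{(t,a,b): t\in C,\ b\in T_tC,\ a\in(\mathcal O(S)\otimes (TC)^{-2})_t,\ ab^2=q(t)\},
$$
and write $\tau(t,a,b)=t$. Locally this is the surface $ab^2=q(t)$, where $q$ is a function with simple zeros on $S$. So it is smooth.

The set $\{b\neq0\}$ is the complement of the zero section in $TC$, and $\tau$ is a submersion on it. The set $\{b=0\}$ is the union of the lines $D_v=\{t=v,\ b=0\}$, $v\in S$. Each $D_v$ is a double component of a fiber of $\tau$.

The form
$$
\omega=b^{-2}\,dt\wedge db
$$
does not depend on the coordinate $t$. Near $D_v$, we may take $t=ab^2$, and then $\omega=da\wedge db$. Hence $\omega$ is holomorphic and nowhere zero on $Y(C,S)$.

\begin{definition}
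A non-constant holomorphic map $H:(C,S)\to(C',S')$ is \emph{admissible} if its critical points are simple and lie outside $S$, and if $S'$ contains $H(S)$ and all critical values of $H$.
\end{definition}

A composition of admissible maps is admissible.

\begin{lemma}\label{lem:etale}
The differential of an admissible map $H$ extends to a local biholomorphism $H_*:Y(C,S)\to Y(C',S')$ with $\tau\circ H_*=H\circ\tau$.
\end{lemma}

\begin{proof}
We work in local coordinates, with $q_1$ defining $S'$. The function $q\cdot(H')^2$ has simple zeros on $S$ and double zeros at the critical points. The function $q_1\circ H$ vanishes there to the same orders. So $q_1\circ H=\gamma\, q\,(H')^2$ with $\gamma$ holomorphic, and we put
$$
H_*(t,a,b)=\big(H(t),\gamma(t)a,H'(t)b\big).
$$
The pull-back of $\omega$ by $H_*$ is $\omega$, so $H_*$ is locally biholomorphic.
\end{proof}

Clearly $(H_1\circ H_2)_*=H_{1*}\circ H_{2*}$. The second part of the next lemma is the topological point of the construction.

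\begin{lemma}\label{lem:null}
\begin{enumerate}
\item Let $C=\Delta_T$ or $\CC$, and let $0\in S$. Then $Y(C,S)$ is Stein and is homotopy equivalent to a wedge of $2$-spheres.
\item Let $0\in S$, and let $\kappa:(\Delta,S)\to(\CC,\Sigma)$ be admissible with $\kappa(S)=\{0\}$. Then $\kappa_*$ is null-homotopic.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The surface $Y=Y(C,S)$ is a closed hypersurface in $C\times\CC^2$. Let $O$ be the complement of the lines $D_v$ with $v\neq0$. The functions $b$ and $y=t/b^2$ identify $O$ with the star-shaped domain $\{yb^2\in C\}\subset\CC^2$. Hence $Y$ is simply connected. By the Thom isomorphism for the pair $(Y,O)$, the reduced homology of $Y$ is concentrated in degree $2$. There, the intersection numbers with the $D_v$, $v\neq0$, identify it with $\bigoplus_{v\neq0}\ZZ$. Whitehead's theorem gives (1).

(2) By (1) and the Hurewicz theorem, it is enough to show that the image of a $2$-cycle has zero intersection number with $D_w$ for $w\in\Sigma\setminus\{0\}$. A point of $\kappa_*^{-1}(D_w)$ satisfies $\kappa(t)=w$ and $\kappa'(t)b=0$. If $b=0$, then $t\in S$ and $\kappa(t)=0$, which is impossible. So the pull-back of $D_w$ is a locally finite sum of fibers $\{t=c\}$ over critical points $c$. Each of them is the divisor of the function $t-c$, and so has zero intersection number with every $2$-cycle.
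\end{proof}

\begin{lemma}\label{lem:W}
Let $\Sigma\subset\CC$ be closed, discrete and non-empty, and put $W=Y(\CC,\Sigma)\times\CC^2$. Then finitely many complete holomorphic vector fields span the tangent space of $W$ at every point. Moreover, $W$ contains a Runge domain biholomorphic to $\CC^4$.
\end{lemma}

\begin{proof}
Let $q$ be an entire function with simple zeros exactly on $\Sigma$, and put $Y_k=\{ab^k=q(t)\}$ for $k=1,2$. For $w\in\Sigma$, the open set $\{b\neq0\}\cup\{t=w,\ b=0\}$ of $Y_k$ is a copy of $\CC^2$ with coordinates $b$ and $y_w=(t-w)/b^k$. The transition maps are $y_w=y_{w'}+(w'-w)/b^k$. So $Y_1$ and $Y_2$ are principal $\CC$-bundles over the same non-separated curve, namely the $b$-line with one origin for each $w\in\Sigma$. Their fiber product is a principal $\CC$-bundle over each of these Stein surfaces, and such bundles are trivial. Therefore $Y_2\times\CC\simeq Y_1\times\CC$, as in \cite{Danielewski}, and $W\simeq Y_1\times\CC^2$.

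The complete fields $b\partial_t+q'\partial_a$, $a\partial_t+q'\partial_b$ and $a\partial_a-b\partial_b$ span $TY_1$. This proves the first assertion.

Kaliman and Kutzschebauch (\cite{KK}) proved that $\{ab=p(x)\}$ has the density property if $p$ is an entire function on $\CC^m$ with smooth reduced zero set. This applies to $W$. A Stein manifold with the density property has an automorphism with an attracting fixed point, whose basin is biholomorphic to a Euclidean space (\cite{Varolin}). The basin is an increasing union of preimages of a small $W$-convex ball, so it is Runge.
\end{proof}

\section{Blaschke products and linearizing coordinates}\label{sec:Blaschke}

In the rest of the paper, $S$ and $S'$ denote finite subsets of $\Delta$ containing $0$. All Blaschke products are finite.

\begin{lemma}\label{lem:merge}
There is a Blaschke product $H_0$ of degree at least $2$ which vanishes on $S$ and has only simple zeros and simple critical points in $\Delta$.
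\end{lemma}

\begin{proof}
Let $B$ be a Blaschke product with simple zeros exactly on $S$, and put $H_0(t)=B(t)(t-w)/(1-wt)$ with $w<1$ close to $1$. The critical points of $H_0$ solve
$$
g_w(t):=(t-w)(1-wt)\frac{B'(t)}{B(t)}=w^2-1.
$$
Let $t_0\in\Delta$ be a zero of order $k$ of $B'$. Then $g_w$ vanishes to order $k$ at $t_0$, and $g_w\to g_1$ on a small fixed disc about $t_0$. By the Hurwitz theorem, $g_w'$ has no zero other than $t_0$ in this disc. So the equation has $k$ simple solutions there. This accounts for $\deg B-1$ of the $\deg B$ critical points of $H_0$ in $\Delta$. The remaining one is simple as well.
\end{proof}

Let $P_0$ consist of $0$ and the critical values of $H_0$ in $\Delta$. For $0<\sigma<1$, consider
$$
H(t)=t\,\frac{t+\sigma}{1+\sigma t},\qquad c=\frac{-\sigma}{1+\sqrt{1-\sigma^2}}.
$$
The point $c$ is the only critical point of $H$ in $\Delta$. We take $\sigma$ so close to $1$ that $P_0\subset\Delta_{|c|}$, and we put
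$$
P_j=H^j(P_0)\cup\{H^i(c):1\leq i\leq j\},\qquad G_j=H^j\circ H_0 .
$$
By the Schwarz lemma, $P_j\subset\Delta_{|c|}$. Hence $H_0:(\Delta,S)\to(\Delta,P_0)$ and $H:(\Delta,P_j)\to(\Delta,P_{j+1})$ are admissible.

Let $\kappa_1=\lim\sigma^{-j}H^j:\Delta\to\CC$ be the Koenigs function, so that $\kappa_1\circ H=\sigma\kappa_1$. Since $|c|<\sigma$, the orbit of $c$ never hits $0$, and $\kappa_1(c)\neq0$. We define
$$
\kappa=\kappa_1\circ H_0,\qquad \Sigma=\kappa_1(P_0)\cup\{\sigma^{-i}\kappa_1(c):i\geq0\}.
$$
The set $\Sigma$ is closed and discrete in $\CC$. Let $U_0$ be a neighborhood of $0$ which $\kappa_1$ maps biholomorphically onto a disc $\Delta_r$. For $\sigma^jT<r$, define
$$
\chi_j:\Delta_T\to U_0,\qquad \chi_j(\zeta)=(\kappa_1|_{U_0})^{-1}(\sigma^j\zeta).
$$
Then $\chi_j$ is univalent and $H\circ\chi_j=\chi_{j+1}$.

\begin{lemma}\label{lem:Koenigs}
Fix $T>0$ and put $U_{j,T}=G_j^{-1}(\chi_j(\Delta_T))$.
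\begin{enumerate}
\item $\chi_j^{-1}(P_j)=\Sigma\cap\Delta_T$ for all large $j$.
\item $G_j=\chi_j\circ\kappa$ on $U_{j,T}$, and every compact subset of $\kappa^{-1}(\Delta_T)$ lies in $U_{j,T}$ for all large $j$.
\item $\kappa:(\Delta,S)\to(\CC,\Sigma)$ is admissible and $\kappa(S)=\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sigma^{-j}\kappa_1(P_j)\subset\Sigma$, which is one inclusion in (1). The finitely many points of $\Sigma\cap\Delta_T$ are the images under $\sigma^{-j}\kappa_1$ of points $H^j(v)$, $v\in P_0$, and $H^{j-i}(c)$ with $i$ bounded. These lie in $U_0$ for large $j$, which gives the other inclusion. Part (2) follows from $\kappa_1\circ G_j=\sigma^j\kappa$ and from $G_j\to0$. By (1) and (2), $\kappa$ is locally the admissible map $G_j$ followed by an isomorphism of pairs. This gives (3).
\end{proof}

Thus the special values seen in $\Delta_T$ do not change once $j$ is large. This will allow us to choose a large ball first and the number of iterations afterwards.

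\section{Stein models and their embeddings}\label{sec:models}

\subsection{The models}
Let $S^*=\{1/\bar v:v\in S\}$ and $Y_S=Y(\PP^1,S\cup S^*)$. Consider the affine quadric
$$
A=\{(t,s)\in\PP^1\times\PP^1:t\neq s\},
$$
which is an affine line bundle over the $t$-sphere. The threefold
$$
Z_S=Y_S\times_{\PP^1}A
$$
is a closed submanifold of a vector bundle over $A$, so it is Stein. Every Stein threefold embeds as a closed submanifold of $\CC^5$ (\cite{EG}, \cite{Schurmann}). We fix such an embedding and regard $Z_S$ as a subset of $\CC^5$. Let $N_S\subset Z_S\times\CC^5$ be a holomorphic subbundle complementary to $TZ_S$. Our model is the Stein manifold
$$
X_S:=N_S\times\CC^5.
$$
It has dimension $10$ and is a vector bundle over $Z_S$. We write its points as $(z,\nu,x)$. The projections to $Y_S$ and to $\PP^1$ are denoted by $\pr$ and $\tau$, on $Z_S$ as well as on $X_S$. For $\delta>0$, we put
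$$
J_{S,\delta}:X_S\to\CC^5\times\CC^5,\qquad J_{S,\delta}(z,\nu,x)=(z+\delta\nu,x).
$$
This map is locally biholomorphic along $Z_S\times\CC^5$.

The set $\{|\tau|=1\}$ is a real analytic Levi-flat hypersurface of $X_S$. It is a fiber bundle over the circle with connected fibers. Its two sides are
$$
X_S^-=\{|\tau|<1\},\qquad X_S^+=\{|\tau|>1\},
$$
and we define $Z_S^\pm$ in the same way.

The bundle $A$ is trivial over $\Delta$, so $Z_S^-\simeq Y(\Delta,S)\times\CC$. The form $\omega$ shows that $c_1(Z_S^-)=0$, and hence $c_1(N_S)=0$ on $Z_S^-$. By Lemma \ref{lem:null}(1) and Grauert's Oka principle, $N_S$ is trivial on $Z_S^-$. We fix a trivialization
\begin{equation}\label{eq:triv}
X_S^-\simeq Y(\Delta,S)\times\CC^3\times\CC^5.
\end{equation}
It respects $\pr$ and the factor $\CC^5$, and $Y(\Delta,S)\times\{0\}$ lies in $Z_S$. In particular $X_S^-$ is Stein. In the coordinate $1/t$, the side $X_S^+$ has the same description, with $S$ and all Blaschke products replaced by their complex conjugates.

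\subsection{Tubes over a Blaschke product}
Let $H:(\Delta,S)\to(\Delta,S')$ be any admissible Blaschke product. By reflection, it is admissible as a map $(\PP^1,S\cup S^*)\to(\PP^1,S'\cup S'^*)$. An affine bundle over a Stein manifold has a holomorphic section. So there is a holomorphic map $\widehat H:Z_S\to Z_{S'}$ with $\pr\circ\widehat H=H_*\circ\pr$. Extend it to an entire map $\widetilde H:\CC^5\to\CC^5$, and consider the H\'enon type automorphism
$$
F_H(x,u)=(\widetilde H(x)+u,x)
$$
of $\CC^5\times\CC^5$. The next proposition replaces $F_H$ by a map which preserves the fibrations.

\begin{proposition}\label{prop:tube}
There is a tube $g_H$ from $X_S$ to $X_{S'}$ such that
\begin{enumerate}
\item $g_H(z,0,0)=(\widehat H(z),0,z)$ for $z\in Z_S$;
\item $\pr\circ g_H=H_*\circ\pr$, and hence $\tau\circ g_H=H\circ\tau$;
\item $J_{S',1}\circ g_H$ and $F_H\circ J_{S,1}$ agree on $Z_S$ and induce the same map on its normal bundle.
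\end{enumerate}
It restricts to tubes from $X_S^\pm$ to $X_{S'}^\pm$.
\end{proposition}

\begin{proof}
The map $\Gamma(z)=(\widehat H(z),0,z)$ is a closed embedding, and $J_{S',1}\circ\Gamma=F_H\circ J_{S,1}$ on $Z_S$. So $(dJ_{S',1})^{-1}\circ d(F_H\circ J_{S,1})$ induces an isomorphism $\ell_0$ from the vector bundle $X_S$ to the normal bundle $\mathcal N$ of $\Gamma$.

Choose holomorphic vector fields $\xi_1,\dots,\xi_r$ on $X_{S'}$ which span the kernel of $d\pr$. Let $\mathbf s(p,c)$ be the point obtained from $p$ by following their local flows for the times $c_1,\dots,c_r$. By Lemma \ref{lem:etale}, $\pr\circ\Gamma=H_*\circ\pr$ is a submersion on $Z_S$. Therefore the $\xi_i$ define a surjective bundle map $Z_S\times\CC^r\to\mathcal N$. Since $Z_S$ is Stein, $\ell_0$ lifts to a bundle map $\ell:X_S\to Z_S\times\CC^r$. For $v$ near $0$ in the fiber over $z$, put $g_H(v)=\mathbf s(\Gamma(z),\ell(v))$. This is a tube which satisfies (1)--(3). The last assertion holds because $H^{-1}(\Delta)=\Delta$ and $H^{-1}(\overline\Delta)=\overline\Delta$.
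\end{proof}

\begin{definition}\label{def:elementary}
A \emph{block} is an $X_S$-convex set $Q$ with $m_s(Q)\subset Q$ for $0\leq s\leq1$. Let $Q\subset X_S$ and $Q'\subset X_{S'}$ be blocks. An \emph{elementary embedding} $\Theta:Q\to Q'$ over $H$ is a map $\Theta=g_H\circ m_\epsilon$ such that
\begin{enumerate}
\item $\Theta$ is a Runge embedding of $Q$ and $\Theta(Q)\subset\Int Q'$;
\item for $|t|=1$, the set $\Theta(Q)\cap\tau^{-1}(t)$ lies in one component of $\tau^{-1}(t)\cap\Int Q'$.
\end{enumerate}
\end{definition}

Every compact subset of $X_S$ lies in the interior of a block. Given $Q$ and $H$, Lemma \ref{lem:tube} shows that $g_H\circ m_\epsilon$ is an elementary embedding if we take first $\epsilon$ small and then $Q'$ large. For given compact sets $K^\pm\subset X_S^\pm$ and small $\epsilon$, it is also a Runge embedding of $K^\pm$ as a map from $X_S^\pm$ to $X_{S'}^\pm$.

\section{A family of balls}\label{sec:balls}

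We fix $S$ and use the notation $H$, $P_j$, $G_j$, $\kappa$, $\Sigma$,  $\chi_j$ of Section \ref{sec:Blaschke}. Put
$$
V=Y(\CC,\Sigma)\times\CC^3\times\CC^5,\qquad V_T=\{|\tau|<T\}\subset V.
$$
For large $j$, Lemma \ref{lem:Koenigs}(1) and \eqref{eq:triv} give a biholomorphism
$$
I_j=\chi_{j*}\times\id:V_T\to\tau^{-1}(\chi_j(\Delta_T))\subset X_{P_j}^-.
$$
The domain $\chi_j(\Delta_T)$ is simply connected. So both the source and the image of $I_j$ are Stein and Runge, in $V$ and in $X^-_{P_j}$ respectively. Consequently, a compact subset of $V_T$ is $V$-convex if and only if its image under $I_j$ is $X_{P_j}^-$-convex.

\begin{lemma}\label{lem:absorb}
Let $L\subset Z_S^-$ be compact. Let $T$ and $j$ be so large that $I_j$ is defined on $V_T$ and $\tau(L)\subset U_{j,T}$. Then $I_j^{-1}(g_{G_j}(L))$ is contained in a Runge domain of $V$ biholomorphic to $\CC^{10}$.
\end{lemma}

\begin{proof}
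Write $V=W\times\CC^6$, where $W=Y(\CC,\Sigma)\times\CC^2$. We first treat the map
$$
\Gamma_0:Z_S^-\to W\times\CC^6,\qquad \Gamma_0(z)=\big(f(z),(\tau(z),z)\big),\quad f(z)=(\kappa_*(\pr(z)),0).
$$
Let $L_1\supset L$ be $Z_S^-$-convex. Let $\phi^1,\phi^2,\dots$ be the flows of the vector fields in Lemma \ref{lem:W}, and let $W_0\subset W$ be the Runge domain of that lemma.

The map $f$ is null-homotopic by Lemma \ref{lem:null}(2). Gromov's Oka principle (\cite{Gromov}) applies to manifolds whose tangent bundle is spanned by finitely many complete fields. So there is a homotopy of holomorphic maps $f_s:Z_S^-\to W$ from a constant $w_0\in W_0$ to $f$. Fix $s_0$. On the Stein manifold $Z_S^-$, the surjection onto $f_{s_0}^*TW$ given by our fields has a holomorphic right inverse. By the implicit function theorem, for $s$ near $s_0$ the map $f_s$ is obtained from $f_{s_0}$ near $L_1$ by applying the flows with holomorphic time functions. By compactness of $[0,1]$, we get
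$$
f(z)=\phi^{i_r}_{h_r(z)}\circ\cdots\circ\phi^{i_1}_{h_1(z)}(w_0)
$$
with $h_1,\dots,h_r$ holomorphic near $L_1$.

The map $z\mapsto(\tau(z),z)$ is a closed embedding of $Z_S^-$ in $\Delta\times\CC^5$. So each $h_i$ is a uniform limit on $L_1$ of functions $k_i(\tau(z),z)$, with $k_i$ a polynomial on $\CC^6$. Consider the automorphism
$$
\Psi_0(w,x)=\big(\phi^{i_r}_{k_r(x)}\circ\cdots\circ\phi^{i_1}_{k_1(x)}(w),x\big)
$$
of $V$. If the approximation is close enough, then $\Gamma_0(L)$ lies in $\mathcal U:=\Psi_0(W_0\times\CC^6)$. This is a Runge domain biholomorphic to $\CC^{10}$.

Now let $Z'$ be the part of $Z_S$ over $U_{j,T}$. By Proposition \ref{prop:tube} and Lemma \ref{lem:Koenigs}(2),
$$
I_j^{-1}\circ g_{G_j}(z)=\big(\kappa_*(\pr(z)),\psi(z),z\big),\qquad z\in Z',
$$
for some holomorphic $\psi:Z'\to\CC^3$. The map $z\mapsto(\kappa(\tau(z)),z)$ is a closed embedding of $Z'$ in $\Delta_T\times\CC^5$, because $\kappa=\chi_j^{-1}\circ G_j$ on $U_{j,T}$. Hence $(0,0,\tau(z))-\psi(z)$ is a uniform limit on $L$ of maps $k(\kappa(\tau(z)),z)$, with $k:\CC\times\CC^5\to\CC^3$ polynomial. The shear
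$$
\Psi_1(y,u,x)=(y,u+k(\tau(y),x),x)
$$
is an automorphism of $V$, and $\Psi_1\circ I_j^{-1}\circ g_{G_j}$ is close to $\Gamma_0$ on $L$. So $\Psi_1^{-1}(\mathcal U)$ is the required domain.
\end{proof}

By a \emph{ball of radius $R$ in $X_S^\pm$}, we mean a Runge embedding of $\overline\BB_R\subset\CC^{10}$ in the Stein manifold $X_S^\pm$. The following proposition is the inductive step.

\begin{proposition}\label{prop:step}
Let $Q\subset X_S$ be a block, let $K^\pm\subset Q\cap X_S^\pm$ be compact, and let $\eta>0$. Let $\lambda^\pm$ be balls of radius $R$ in $X_S^\pm$ with $\lambda^\pm(\overline\BB_R)\subset K^\pm$. Then there are elementary embeddings $\Theta':Q\to Q'$ and $\Theta'':Q'\to Q''$, with $Q''\subset X_{S''}$, and balls $\mu^\pm$ of radius $R''>R+1$ in $X_{S''}^\pm$, such that $\Theta=\Theta''\circ\Theta'$ satisfies
\begin{enumerate}
\item $\Theta(K^\pm)\subset\mu^\pm(\BB_{R''})$ and $\mu^\pm(\overline\BB_{R''})\subset\Int Q''$;
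\item $|(\mu^\pm)^{-1}\circ\Theta\circ\lambda^\pm-\id|<\eta$ on $\overline\BB_R$;
\item $\tau\circ\Theta=G\circ\tau$ for a Blaschke product $G$ with $|G'|\geq2$ on the unit circle.
\end{enumerate}
\end{proposition}

\begin{proof}
We describe the negative side and omit the sign. Each constant and each block below only has to be large enough or small enough, so it can be chosen for both sides at once.

\smallskip
\noindent\textbf{Step 1.} \emph{The first embedding.}
Let $L$ be the projection of $K$ to $Z_S$. Choose $T_0$ with $\kappa(\tau(K))\subset\Delta_{T_0}$, and then $j_0$ so large that Lemma \ref{lem:absorb} applies to $L$, $T_0$ and $j_0$. It gives an injective holomorphic map $\Lambda_0:\CC^{10}\to V$ with Runge image.

Let $\Theta'=g_{G_{j_0}}\circ m_{\epsilon'}$ and $\beta=I_{j_0}^{-1}\circ\Theta'$. For small $\epsilon'$, the map $\Theta'$ is a Runge embedding of $Q$, the map $\beta$ is a Runge embedding of $K$ from $X_S^-$ to $V$, and $\beta(K)\subset\Lambda_0(\CC^{10})$. Choose a $Y(\CC,\Sigma)$-convex set $L_1\subset Y(\Delta_{T_0},\Sigma)$ and a closed ball $B\subset\CC^8$ about $0$ with $\beta(K)\subset L_1\times B$. Choose a block $Q'\subset X_{P_{j_0}}$ which contains $I_{j_0}(L_1\times B)$ and makes $\Theta'$ elementary.

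\smallskip
\noindent\textbf{Step 2.} \emph{The large ball.}
The map $\Lambda_0^{-1}\circ\beta\circ\lambda$ is a Runge embedding of $\overline\BB_R$ in $\CC^{10}$. By Lemma \ref{lem:fibered} with $Y$ a point, we can compose $\Lambda_0$ with an automorphism of $\CC^{10}$ to obtain $\Lambda:\CC^{10}\to V$ with
\begin{equation}\label{eq:Lambda}
|\Lambda^{-1}\circ\beta\circ\lambda-\id|<\eta\quad\textrm{on }\overline\BB_R.
\end{equation}
Choose $R''>R+1$ and then $T>T_0$ so that
\begin{equation}\label{eq:contain}
\beta(K)\subset\Lambda(\BB_{R''}),\qquad \Lambda(\overline\BB_{R''})\subset V_T.
\end{equation}

\smallskip
\noindent\textbf{Step 3.} \emph{The second embedding.}
Choose $j>j_0$ so large that $I_j$ is defined on $V_T$ and that $|G_j'|\geq2$ on the circle. This is possible because $|H_0'|>1$ and $|H'|>1$ there. Put $S''=P_j$ and $\Theta''=g_{H^{j-j_0}}\circ m_{\epsilon''}$. We take $\epsilon''$ so small that $\Theta''$ is a Runge embedding of $Q'$, and also of $I_{j_0}(L_1\times B)$ as a map between the negative sides. Then
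$$
\theta=I_j^{-1}\circ\Theta''\circ I_{j_0}
$$
is a Runge embedding of $L_1\times B$ in $V$. Since $H^{j-j_0}\circ\chi_{j_0}=\chi_j$, it has the form $\theta(y,u)=(y,\theta_y(u))$.

A tube is locally biholomorphic along the whole zero section. So $y\mapsto D\theta_y(0)\in GL_8(\CC)$ is defined on all of $Y(\Delta_{T_0},\Sigma)$. It is null-homotopic, by Lemma \ref{lem:null}(1) and because $\pi_2(GL_8(\CC))=0$. Lemma \ref{lem:fibered} gives an automorphism $\Psi$ of $V$, preserving $y$, with $\Psi\circ\theta$ as close to $\id$ on $L_1\times B$ as we wish.

Since $\Psi$ preserves $V_T$, we can define
$$
\mu=I_j\circ\Psi^{-1}\circ\Lambda
$$
near $\overline\BB_{R''}$. It is a ball in $X_{S''}^-$, and
$$
\mu^{-1}\circ\Theta=\Lambda^{-1}\circ(\Psi\circ\theta)\circ\beta\quad\textrm{on }K.
$$
If $\Psi\circ\theta$ is close enough to $\id$, then \eqref{eq:contain} gives $\Theta(K)\subset\mu(\BB_{R''})$, and \eqref{eq:Lambda} gives (2). Property (3) holds with $G=G_j$. It remains to choose $Q''$ so large that $\Theta''$ is elementary and $\mu(\overline\BB_{R''})\subset\Int Q''$.
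\end{proof}

\section{Proof of Theorem \ref{thm:abstract}}\label{sec:proof}

We start with $S_1=\{0\}$. Let $Q_1\subset X_{S_1}$ be a block whose interior contains a small ball $\lambda_1^\pm$ on each side, and a loop $\gamma$ in $\{|\tau|=1\}$ on which $\tau$ has degree $1$. Repeated use of Proposition \ref{prop:step} gives elementary embeddings
\begin{equation}\label{eq:sequence}
Q_1\xrightarrow{\ \Theta_1\ }Q_2\xrightarrow{\ \Theta_2\ }Q_3\xrightarrow{\ \Theta_3\ }\cdots,\qquad Q_\nu\subset X_{S_\nu},
\end{equation}
and balls $\lambda_k^\pm$ in $\Int Q_{2k-1}$. At the $k$-th step we take $\eta=2^{-k}$. We take for $K^\pm$ the union of $\lambda_k^\pm(\overline\BB_{R_k})$ and the images in $Q_{2k-1}$ of the sets
$$
Q_\nu\cap\{|\tau|^{\mp1}\leq1-1/k\},\qquad \nu\leq 2k-1.
$$

Let $X$ be the direct limit of the manifolds $\Int Q_\nu$. We regard $Q_\nu$ as a compact subset of $X$, and write $\tau_\nu$ for the function $\tau$ on it. On $Q_\nu$, the function $\tau_{\nu+1}$ is a Blaschke product of $\tau_\nu$. So the sets $\{|\tau_\nu|<1\}$, $\{|\tau_\nu|=1\}$ and $\{|\tau_\nu|>1\}$ are compatible, and they define a partition
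$$
X=\Omega^-\cup M\cup\Omega^+.
$$
Since $S_\nu\cup S_\nu^*$ does not meet the circle, $\tau_\nu$ is a submersion along $M$. Hence $M$ is a closed real analytic Levi-flat hypersurface, and it is the boundary of both $\Omega^-$ and $\Omega^+$ in $X$.

By the choice of $K^\pm$, the balls $\lambda_k^\pm$ cover $\Omega^\pm$. Lemma \ref{lem:criterion} shows that $\Omega^\pm$ is biholomorphic to $\CC^{10}$. In particular, $X$ is connected.

The manifold $X$ is exhausted by the compact sets $Q_\nu$. Each $Q_\nu$ is $X_{S_{\nu+1}}$-convex and lies in the Stein Runge open set $\Int Q_{\nu+1}$ of $X_{S_{\nu+1}}$. So the $\Int Q_\nu$ form an increasing sequence of Stein open sets, each Runge in the next. Therefore $X$ is Stein.

Finally, let $p\in M$ and let $O\subset M$ be a non-empty relatively compact open set. For some $\nu$, both lie in $Q_\nu$, and $\tau_\nu(O)$ contains an arc. By Proposition \ref{prop:step}(3), $\tau_{\nu'}(O)$ is the whole circle for large $\nu'$. So there is $p'\in O$ with $\tau_{\nu'}(p')=\tau_{\nu'}(p)$. By Definition \ref{def:elementary}(2), $p$ and $p'$ lie in the same leaf. Hence every leaf is dense, and $M$ is connected. \hfill$\Box$

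\begin{remark}\label{rem:homology}
Both sides of $M$ are contractible, so $H_2(X,\ZZ)\simeq H_1(M,\ZZ)$ by the Mayer--Vietoris sequence. Every $\tau_\nu$ has non-zero degree on $\gamma$, so $\gamma$ has infinite order in $H_1(M,\ZZ)$. Thus $H_2(X,\ZZ)\neq0$. In particular, no choice of the parameters makes $X$ biholomorphic to $\CC^{10}$.
\end{remark}

\section{Embedding in Euclidean space}\label{sec:embedding}

In this section, we prove Theorem \ref{thm:main}. It is enough to treat $n=10$ and then take the product with $\CC^{n-10}$. We keep the sequence \eqref{eq:sequence} and write $J_{\nu,\delta}=J_{S_\nu,\delta}$.

\subsection{Comparison with H\'enon type maps}
We apply Lemma \ref{lem:tube} to $X_{S_\nu}$ viewed as a vector bundle over $Z_{S_\nu}\times\CC^5$. It gives $\delta_\nu\in(0,1)$ such that $J_{\nu,\delta}$ is a Runge embedding of $Q_\nu$ in $\CC^{10}$ for $0<\delta\leq\delta_\nu$. Put $e_\nu^0=J_{\nu,\delta_\nu}$.

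\begin{lemma}\label{lem:compare}
The map $e_\nu^0$ is a uniform limit on $Q_\nu$ of maps $\Phi\circ e^0_{\nu+1}\circ\Theta_\nu$, where $\Phi$ is an automorphism of $\CC^{10}$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:AL}, it is enough to pass from $e^0_{\nu+1}\circ\Theta_\nu$ to $e^0_\nu$ by finitely many isotopies of Runge embeddings of $Q_\nu$ and compositions with automorphisms.

Write $\Theta_\nu=g\circ m_\epsilon$ with $g=g_H$, and put $F=F_H$. Consider the two families
$$
J_{\nu+1,\delta}\circ g\quad(\delta_{\nu+1}\leq\delta\leq1),\qquad (1-s)\,J_{\nu+1,1}\circ g+s\,F\circ J_{\nu,1}\quad(0\leq s\leq1).
$$
By Proposition \ref{prop:tube}(1) and (3), all these maps are tubes, and all of them restrict to $z\mapsto(\widehat H(z),z)$ on $Z_{S_\nu}$. By Lemma \ref{lem:tube}, there is $\rho<\min\{\epsilon,\delta_\nu\}$ such that their compositions with $m_\rho$ are Runge embeddings of $Q_\nu$.

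Since $Q_\nu$ is a block, the maps $e^0_{\nu+1}\circ g\circ m_s$, $\rho\leq s\leq\epsilon$, are Runge embeddings of $Q_\nu$. They lead from $e^0_{\nu+1}\circ\Theta_\nu$ to $J_{\nu+1,\delta_{\nu+1}}\circ g\circ m_\rho$. The two families above then lead to $F\circ J_{\nu,1}\circ m_\rho$. This map is $J_{\nu,\rho}$ followed by the automorphism $(x,u)\mapsto F(x,\rho u)$. Finally, the maps $J_{\nu,\delta}$, $\rho\leq\delta\leq\delta_\nu$, lead to $e_\nu^0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:compare}, we can choose inductively maps $e_\nu=\Phi_\nu\circ e_\nu^0$, with $\Phi_\nu$ an automorphism, so that $e_{\nu+1}$ is as close to $e_\nu$ on $Q_\nu$ as we wish. The first automorphism $\Phi_1$ is arbitrary.

Choose a Stein Runge neighborhood $U$ of $e_{\nu+1}(Q_\nu)$ which is relatively compact in $e_{\nu+1}(\Int Q_{\nu+1})$. Let $e$ be a holomorphic map on $\Int Q_{\nu+1}$ which is close enough to $e_{\nu+1}$. Then $e$ is injective near $Q_\nu$, it has an inverse on $U$, and $e(Q_\nu)\subset U$. By Lemma \ref{lem:convex}, $e(Q_\nu)$ is polynomially convex.

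Hence, if the approximations improve fast enough, the $e_\nu$ converge to an injective holomorphic map $e:X\to\CC^{10}$ such that
\begin{equation}\label{eq:limit}
e(Q_\nu)\textrm{ is polynomially convex and }e_{\nu+1}(Q_\nu)\subset e(X)
\end{equation}
for all $\nu$. So $e(X)$ is a pseudoconvex Runge domain. Properties (1) and (2) follow from Theorem \ref{thm:abstract}.

To get (3), we adjust $e_{\nu+1}$ at each step. The set $L=e_{\nu+1}(Q_\nu)$ is polynomially convex. Choose a finite subset $\mathcal P$ of $\BB_\nu\setminus L$ which is $1/\nu$-dense in $\BB_\nu\setminus L$. The set $(M\cap\Int Q_{\nu+1})\setminus Q_\nu$ is infinite, because $\{|\tau|=1\}$ is connected and non-compact in $X_{S_{\nu+1}}$. Take as many points in it as there are in $\mathcal P$, and move their images to $\mathcal P$ along disjoint paths in the connected set $\CC^{10}\setminus L$. The union of $L$ and a finite set is polynomially convex. So Theorem \ref{thm:AL} gives an automorphism which is close to $\id$ near $L$ and carries these points close to $\mathcal P$. We compose $e_{\nu+1}$ with it.

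In the limit, every point of $\BB_\nu\setminus e_{\nu+1}(Q_\nu)$ is within distance $2/\nu$ of $e(M)$. By \eqref{eq:limit}, the complement of $e(X)$ lies in the closure of $e(M)$. Since $M$ is the boundary of both $\Omega^\pm$ in $X$, this proves (3).

It remains to choose $Q_1$ and $\Phi_1$ for the last assertion. Over $\CC$, the threefold $Z_{S_1}$ is a copy of $\CC^3$ with coordinates $(a,b,u)$, where $t=ab^2$ and $u=1/(s-t)$. So the part of $X_{S_1}$ over $\CC$ is $\CC^3\times\CC^7$. The map
$$
(z_1,\dots,z_{10})\mapsto\Big(\frac{z_1}{(1+z_2)^2},\,1+z_2,\,z_3,\dots,z_{10}\Big)
$$
is a tube along the $z_1$-axis; the image of the axis is closed in $X_{S_1}$ because it is a graph over the closed line $\{s=\infty\}$ of $A$. Its composition with $\tau$ is $z_1$. By Lemma \ref{lem:tube}, we obtain a Runge embedding $\iota$ of $\overline\BB_{R+1}$ in $X_{S_1}$ with $\tau\circ\iota=z_1$.

We take $Q_1$ with $\iota(\overline\BB_{R+1})\subset\Int Q_1$. By Lemma \ref{lem:fibered}, we can choose $\Phi_1$ so that $e_1\circ\iota$, and hence $e\circ\iota$, is close to $\id$ on $\overline\BB_{R+1}$. Then $\BB_R\subset e(X)$, and $\varphi=z_1\circ(e\circ\iota)^{-1}=\tau_1\circ e^{-1}$ has the required properties on $\BB_R$. \hfill$\Box$

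\begin{thebibliography}{99}

\bibitem{Ahn} T. Ahn, \emph{Generalized H\'enon mappings and foliation by injective Brody curves}, arXiv:1410.6576.

\bibitem{AL} E. Anders\'en and L. Lempert, \emph{On the group of holomorphic automorphisms of $\CC^n$}, Invent. Math. \textbf{110} (1992), 371--388.

\bibitem{CD} S. Cantat and R. Dujardin, \emph{Some rigidity results for polynomial automorphisms of $\CC^2$}, arXiv:2411.10339.

\bibitem{Danielewski} W. Danielewski, \emph{On a cancellation problem and automorphism groups of affine algebraic varieties}, preprint, Warsaw, 1989.

\bibitem{DP} A. Dubouloz and K. Palka, \emph{The Jacobian conjecture fails for pseudo-planes}, Adv. Math. \textbf{339} (2018), 248--284.

\bibitem{EG} Y. Eliashberg and M. Gromov, \emph{Embeddings of Stein manifolds of dimension $n$ into the affine space of dimension $3n/2+1$}, Ann. of Math. \textbf{136} (1992), 123--135.

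\bibitem{Fornaess} J. E. Forn{\ae}ss, \emph{Short $\CC^k$}, Adv. Stud. Pure Math. \textbf{42} (2004), 95--108.

\bibitem{Forstneric} F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, 2nd ed., Springer, 2017.

\bibitem{FR} F. Forstneri\v c and J.-P. Rosay, \emph{Approximation of biholomorphic mappings by automorphisms of $\CC^n$}, Invent. Math. \textbf{112} (1993), 323--349; erratum, \textbf{118} (1994), 573--574.

\bibitem{FW} F. Forstneri\v c and E. F. Wold, \emph{Oka domains in Euclidean spaces}, Int. Math. Res. Not. (2024).

\bibitem{Globevnik} J. Globevnik, \emph{On Fatou--Bieberbach domains}, Math. Z. \textbf{229} (1998), 91--106.

\bibitem{Gromov} M. Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. \textbf{2} (1989), 851--897.

\bibitem{Guillot} A. Guillot, \emph{Sur les \'equations d'Halphen et les actions de $SL_2(\CC)$}, Publ. Math. IH\'ES \textbf{105} (2007), 221--294.

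\bibitem{HKR} G. Huang, F. Kutzschebauch and F. Rong, \emph{Non-Runge Fatou--Bieberbach domains in Stein manifolds with the density property and non-tame families of Stein structures}, arXiv:2603.04903.

\bibitem{HO} J. H. Hubbard and R. W. Oberste-Vorth, \emph{H\'enon mappings in the complex domain I}, Publ. Math. IH\'ES \textbf{79} (1994), 5--46.

\bibitem{KK} S. Kaliman and F. Kutzschebauch, \emph{Density property for hypersurfaces $UV=P(\bar X)$}, Math. Z. \textbf{258} (2008), 115--131.

\bibitem{Kutzschebauch} F. Kutzschebauch, \emph{Anders\'en--Lempert-theory with parameters: a representation theoretic point of view}, J. Algebra Appl. \textbf{4} (2005), 325--340.

\bibitem{RR} J.-P. Rosay and W. Rudin, \emph{Holomorphic maps from $\CC^n$ to $\CC^n$}, Trans. Amer. Math. Soc. \textbf{310} (1988), 47--86.

\bibitem{Schurmann} J. Sch\"urmann, \emph{Embeddings of Stein spaces into affine spaces of minimal dimension}, Math. Ann. \textbf{307} (1997), 381--399.

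\bibitem{Stensones} B. Stens{\o}nes, \emph{Fatou--Bieberbach domains with $C^\infty$-smooth boundary}, Ann. of Math. \textbf{145} (1997), 365--377.

\bibitem{Varolin} D. Varolin, \emph{The density property for complex manifolds and geometric structures II}, Internat. J. Math. \textbf{11} (2000), 837--847.

\bibitem{Wold} E. F. Wold, \emph{Fatou--Bieberbach domains}, Internat. J. Math. \textbf{16} (2005), 1119--1130.

\end{thebibliography}

\end{document}
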